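\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rk}{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\Gen}{\mathscr{G}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title[On Wiegold's BFC conjecture]{On Wiegold's BFC conjecture and subgroups
close to normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a group in which no element has more than $n$ conjugates.
Wiegold's conjecture, which goes back to 1957, is that the derived subgroup
of $G$ has order at most $n^{(1+\log_2 n)/2}$. We prove this, without using
the classification of finite simple groups. The main step is an optimal form
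of the theorem of Schlichting and Bergman--Lenstra: if a subgroup $H$ meets
each of its conjugates in index at most~$n$, then
$|H:H\cap N|\,|N:H\cap N|\leq n^2$ for some normal subgroup~$N$.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}
\noindent
Let $G$ be a group whose conjugacy classes all have size at most~$n$. Such
groups are called BFC groups, and B.~H.~Neumann showed that their derived
subgroups are finite~\cite{BHN}. Wiegold~\cite{Wiegold} gave the first bound
for $\abs{G'}$ in terms of~$n$. His conjecture, in the form stated
in~\cite{GM}, is that $\abs{G'}\leq n^{(1+\log n)/2}$. Here and below,
logarithms are to base two.

Vaughan-Lee settled the nilpotent case~\cite{VL}. For soluble groups,
P.~M.~Neumann and Vaughan-Lee~\cite{NVL} obtained the bound
$n^{(c+\log n)/2}$ with $c=5$. For arbitrary groups, the classification of
finite simple groups led to $c=41$ (Cartwright~\cite{Cartwright}), to $c=13$
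(Segal and Shalev~\cite{SS}) and to $c=7$ (Guralnick and Mar\'oti~\cite{GM}).
The last of these is the best earlier bound known to us.

Our method comes from the work of Green, H\'ethelyi and Mazza on Oliver's
$p$-group conjecture~\cite{GHM}. They maximize a supermodular measure on the
subgroups of an abelian normal subgroup, and then compare a maximizer with its
conjugates in order to produce a normal one. We extend the measure from
subgroups to random elements. This makes the argument available in every
finite group, and leads to the following result.

\begin{theorem}
\label{thm:main}
Suppose that every conjugacy class of the group $G$ has at most $n$ elements.
Then Wiegold's conjecture holds for~$G$; that is,
\[
\abs{G'}\leq n^{(1+\log n)/2} \, .
\]
\end{theorem}

\begin{rk}
Equality holds with $n=2^k$ for any Schur cover of the elementary abelian
group of order~$2^{k+1}$. There is also an arithmetical version of the
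conjecture, in which $\log n$ is replaced by the number of prime factors
of~$n$. We do not treat that version.
\end{rk}

\noindent
Theorem~\ref{thm:main} rests on the next two results. The first covers soluble
groups, under a weaker hypothesis which is suited to induction. The second is
used to pass from soluble groups to all groups.

\begin{theorem}
\label{thm:soluble}
Suppose that $G$ is a finite soluble group and that $D$ is a normal subgroup
with $G/D$ cyclic. If every $x\in G$ with $G=D\langle x\rangle$ has at most
$n$ conjugates, then $\abs{G'}\leq n^{(1+\log n)/2}$.
\end{theorem}

\begin{theorem}
\label{thm:central}
Suppose that every conjugacy class of the group $G$ has at most $n$ elements,
and let $0<\lambda<1$. Then $G$ has a normal subgroup $A$ such that
\[
\abs{G:A}^{\lambda}\,\abs{[A,G]}^{1-\lambda}\leq n \, .
\]
If $G$ is finite, then $n$ may be replaced by the geometric mean of the
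numbers $\abs{G:C_G(x)}$ for $x\in G$.
\end{theorem}

\noindent
Behind Theorem~\ref{thm:central} lies the answer to a second question. Let $H$
be a subgroup of~$G$ with $\abs{H:H\cap H^g}\leq n$ for all $g\in G$.
Schlichting~\cite{Schlichting} and Bergman and Lenstra~\cite{BL} proved that
$H$ is then commensurable with a normal subgroup~$N$, and that the indices
$\abs{H:H\cap N}$ and $\abs{N:H\cap N}$ can be bounded in terms of~$n$. How
large must the bounds be? An explicit estimate is due to P.~M.~Neumann
(see~\cite{BL}). Kazhdan and Polishchuk~\cite{KP} adapted it to almost
invariant subspaces, and asked for a bound which is polynomial in the
dimensions. Polishchuk and Ryan~\cite{PR} recently obtained one by working in
modular lattices. Subgroup lattices are rarely modular, and we know of no
earlier bound for general groups which is polynomial in~$n$.

\begin{theorem}
\label{thm:normal}
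Let $H$ be a subgroup of the group $G$ such that $\abs{H:H\cap H^g}\leq n$
for all $g\in G$, and let $0<\lambda<1$. Then $G$ has a normal subgroup $N$
such that
\[
\abs{H:H\cap N}^{\lambda}\,\abs{N:H\cap N}^{1-\lambda}\leq n \, .
\]
In particular, there is a normal subgroup $N$ with
\[
\abs{H:H\cap N}\,\abs{N:H\cap N}\leq n^2 \, .
\]
If $G$ is finite, then $n$ may be replaced by the geometric mean of the
numbers $\abs{H:H\cap H^g}$ for $g\in G$.
\end{theorem}

\begin{rk}
The bound $n^2$ is optimal to within a factor of~$3$ for infinitely many~$n$.
Examples are given in~\S\ref{section:finite}.
\end{rk}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
As $G'$ is finite~\cite{BHN}, some finitely generated subgroup of $G$ has the
same derived subgroup. So we may take $G$ to be finitely generated. Then
$Z(G)$ has finite index, and it contains a torsion-free subgroup $Z_0$ of
finite index. Since $Z_0\cap G'=1$, we may replace $G$ by the finite group
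$G/Z_0$. If $G$ is soluble, apply Theorem~\ref{thm:soluble} with $D=G$. If it
is not, apply Theorem~\ref{thm:insoluble}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:soluble}]
This is part~(\ref{enum:a}) of Theorem~\ref{thm:induction}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:central}]
Let $H$ be the diagonal subgroup of $G\times G$. The index of
$H\cap H^{(x,y)}$ in $H$ equals $\abs{G:C_G(xy^{-1})}$, so
Theorem~\ref{thm:normal} provides a normal subgroup $N$ of $G\times G$.
We have $H\cap N=\{(a,a)\mid a\in A\}$ for some $A\trianglelefteq G$, and
$\abs{H:H\cap N}=\abs{G:A}$. Taking commutators with $G\times 1$ shows that
$N$ contains $[A,G]\times 1$. This subgroup meets $H$ trivially, and so
$\abs{[A,G]}\leq\abs{N:H\cap N}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:normal}]
The finite case is Corollary~\ref{coroll:finite}, and the general case is
Theorem~\ref{thm:infinite}.
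\end{proof}

\emph{Structure of the paper} \quad
Notation is fixed in \S\ref{section:notation}. In \S\ref{section:measure} we
define the measure of a random element and prove that it is supermodular.
Theorem~\ref{thm:normal} is established for finite groups in
\S\ref{section:finite} and for infinite groups in \S\ref{section:infinite}.
The soluble and insoluble cases of Wiegold's conjecture occupy
\S\ref{section:soluble} and \S\ref{section:insoluble}. As a further
application, the short \S\ref{section:commuting} gives a polynomial version
of P.~M.~Neumann's theorem on the commuting probability.

\section{Notation and conventions}
\label{section:notation}
\noindent
Groups act on the right, $[a,b]=a^{-1}b^{-1}ab$, and $x^G$ is the conjugacy
class of $x$ in~$G$. An upper bound for the class sizes of $G$ is inherited by
all subgroups and quotients. For real $r\geq 1$ we put
\[
T(r):=r^{(1+\log r)/2} \, , \quad\text{so that}\quad T(2^t)=2^{t(t+1)/2} \, .
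\]
The function $T$ is increasing, and
\begin{equation}
\label{eqn:T}
T(r)=r\,T(r/2)\geq r \quad (r\geq 2) \, , \qquad
T(r)\,T(s)\leq T(rs) \quad (r,s\geq 1) \, .
\end{equation}

All our random variables take finitely many values. The entropy of $X$ is
$h(X)=-\sum_x\Prob(X=x)\log\Prob(X=x)$. The conditional entropy $h(X\mid Y)$
is the average, over the values $y$ of~$Y$, of the entropy of $X$ conditioned
on $Y=y$. We need three standard facts, which may be found in
\cite[Chapter~2]{CT}. The first is the chain rule
$h(X,Y)=h(Y)+h(X\mid Y)$. The second is that $h(X\mid Y)\leq h(X\mid f(Y))$
for every function~$f$. The third is that $h(X\mid Y)\leq h(X)$, with equality
only if $X$ and $Y$ are independent.

\section{A measuring lemma for random elements}
\label{section:measure}
\noindent
If a finite group acts on a finite module~$V$, then each subgroup $H$ has a
measure $j_H(V)=\abs{H}\abs{C_V(H)}/\abs{V}$. The proof of
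\cite[Theorem~1.4]{GHM} turns on the inequality
\begin{equation}
\label{eqn:MS}
j_{HK}(V)\,j_{H\cap K}(V)\geq j_H(V)\,j_K(V) \, ,
\end{equation}
which is taken there from Meierfrankenfeld and Stellmacher~\cite{MS} and
belongs to the measuring arguments of Chermak and Delgado~\cite{CD}. In our
setting the module becomes a permutation representation, and the index of the
fixed subspace becomes the mean length of an orbit. The difficulty is that
$HK$ need not be a subgroup, while $\langle H,K\rangle$ may have very long
orbits. We therefore measure probability distributions.

\begin{defn}
Let the finite group $G$ act on a nonempty finite set~$\Omega$, and fix
$0<\lambda<1$. For a random element $X$ of~$G$ put
\[
j(X):=\lambda\,h(X)-\frac{1}{\abs{\Omega}}\sum_{\omega\in\Omega}h(\omega X)\, .
\]
This depends only on the distribution of~$X$. Observe that $j(aXb)=j(X)$ for
all $a,b\in G$.
\end{defn}

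\begin{lemma}
\label{lemma:measure}
Let $X$ and $Y$ be independent random elements of~$G$, and put $Z=XY$. For $z$
in the support of~$Z$, let $X_z$ denote $X$ conditioned on $Z=z$. Then
\[
j(Z)+\sum_z\Prob(Z=z)\,j(X_z)\geq j(X)+j(Y) \, .
\]
\end{lemma}

\begin{proof}
The pairs $(X,Z)$ and $(X,Y)$ determine each other, so
\begin{equation}
\label{eqn:orders}
h(Z)+h(X\mid Z)=h(X)+h(Y) \, .
\end{equation}
Now let $\omega\in\Omega$. Since $\omega Z$ is a function of~$Z$, and $Y$ is
independent of $\omega X$, we have
\begin{align*}
h(\omega Z)+h(\omega X\mid Z)
 &\leq h(\omega Z)+h(\omega X\mid\omega Z) \\
 &= h(\omega X)+h(\omega XY\mid\omega X) \\
 &= h(\omega X)+\sum_{\omega'\in\Omega}\Prob(\omega X=\omega')\,h(\omega'Y)\, .
\end{align*}
As $X$ permutes~$\Omega$, we have $\sum_\omega\Prob(\omega X=\omega')=1$ for
each~$\omega'$. Summing over $\omega$ therefore gives
\begin{equation}
\label{eqn:orbits}
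\sum_\omega h(\omega Z)+\sum_\omega h(\omega X\mid Z)
\leq\sum_\omega h(\omega X)+\sum_\omega h(\omega Y) \, .
\end{equation}
Multiply Eqn.~\eqref{eqn:orders} by~$\lambda$, and subtract
Eqn.~\eqref{eqn:orbits} divided by~$\abs{\Omega}$.
\end{proof}

\begin{rk}
If $X$ and $Y$ are uniform on subgroups $H$ and~$K$, then $Z$ is uniform on
the set $HK$ and each $X_z$ is uniform on a coset of $H\cap K$. So the lemma
is the logarithmic counterpart of Eqn.~\eqref{eqn:MS}.

Splitting an independent pair into its product and a fibre is a familiar
device in analysis. It underlies Ball's inequality for Brascamp--Lieb
constants, which were studied for homomorphisms of finite groups by Bennett
and Jeong~\cite{BJ}, and it is central to the proof of Marton's
conjecture~\cite{GGMT}. The maps $x\mapsto\omega x$ are not homomorphisms, and
the average over $\omega$ is what makes up for this.
\end{rk}

\section{Maximizers and normal subgroups}
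\label{section:finite}

\begin{theorem}
\label{thm:maximizer}
Let the finite group $G$ act on a nonempty finite set~$\Omega$, and let
$0<\lambda<1$. Then $j$ attains its maximum at the uniform distribution on
some normal subgroup of~$G$.
\end{theorem}

\begin{proof}
The distributions on $G$ form a compact set, on which $j$ and $h$ are
continuous. Let $j_0$ be the maximum of~$j$, and choose $X$ with $j(X)=j_0$
and with $h(X)$ as large as possible. After a translation we may assume that
the support $S$ of $X$ contains~$1$.

Fix $g\in G$, and let $Y$ be independent of $X$ and distributed as $g^{-1}Xg$.
Then $j(Y)=j_0$. Each term $j(X_z)$ in Lemma~\ref{lemma:measure} is at
most~$j_0$, and so $j(XY)=j_0$. The choice of $X$ now gives
\[
h(XY)\leq h(X)=h(XY\mid Y) \, ,
\]
which forces $XY$ to be independent of~$Y$. In other words, $Xy$ has the same
distribution for all $y\in S^g$. As $1\in S^g$, this is the distribution
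of~$X$.

Since $g$ was arbitrary, the distribution of $X$ is invariant under right
multiplication by the normal closure $N$ of~$S$. It is also supported on~$N$.
Hence $X$ is uniform on~$N$.
\end{proof}

\begin{rk}
For the natural action of the symmetric group, the resulting sharp entropy
inequality is due to Bristiel and Caputo~\cite{BC}.
\end{rk}

\begin{corollary}
\label{coroll:finite}
Let $H$ be a subgroup of the finite group~$G$, let $0<\lambda<1$, and let $n$
be the geometric mean of the numbers $\abs{H:H\cap H^g}$ for $g\in G$. Then
some normal subgroup $N$ of $G$ satisfies
\[
\abs{H:H\cap N}^{\lambda}\,\abs{N:H\cap N}^{1-\lambda}\leq n \, .
\]
\end{corollary}

\begin{proof}
Take $\Omega$ to be the set of right cosets of~$H$. If $X$ is uniform on a
subgroup~$U$ and $\omega=Hg$, then $\omega X$ is uniform on an orbit of length
$\abs{U:U\cap H^g}$. Let $N$ be given by Theorem~\ref{thm:maximizer}.
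Comparing $U=H$ with $U=N$, we find that
\[
\lambda\log\abs{H}-\log n\leq\lambda\log\abs{N}-\log\abs{N:H\cap N} \, .
\]
Subtract $\lambda\log\abs{H\cap N}$ from both sides and rearrange.
\end{proof}

\begin{rk}
Here are the examples promised in the introduction. Let $r\geq2$, and form
$G=S_3\wr\mathrm{GL}_r(2)$ using the action on the nonzero vectors of
$\mathbb{F}_2^r$. The subgroup $V=C_3^{2^r-1}$ of the base group is minimal
normal and self-centralizing, so it lies in every nontrivial normal subgroup.
Let $H\leq V$ be the product of the $2^{r-1}$ factors indexed by the
complement of a hyperplane. Two distinct complements share $2^{r-2}$ vectors,
and so we may take $n=3^{2^{r-2}}$. The product
$\abs{H:H\cap N}\abs{N:H\cap N}$ equals $n^2$ for $N=1$, and is at least
$\abs{V:H}=n^2/3$ for every other normal subgroup~$N$.
\end{rk}

\begin{rk}
Bergman and Lenstra also allow $g$ to range over a subgroup $K$ only, and
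obtain a subgroup $N$ normalized by~$K$. For that version no polynomial bound
exists. Let $G$ be the extended affine Weyl group of type $\tilde A_{m-1}$.
Let $H\cong S_m$ be the stabilizer of a vertex of an alcove, and let
$K\cong C_m$ permute the vertices of this alcove cyclically. For $g\in K$, the
indices $\abs{H:H\cap H^g}$ are binomial coefficients $\binom mi\leq 2^m$. If
$N$ is commensurable with $H$ and normalized by~$K$, then $NK$ is finite and
so fixes a point. The only point fixed by $K$ is the barycentre of the alcove,
and its stabilizer in $H$ is trivial. Thus $\abs{H:H\cap N}=m!$.
\end{rk}

\section{Infinite groups}
\label{section:infinite}
\noindent
Besides the qualitative theorem of \cite{Schlichting,BL} quoted in the
introduction, this section uses two classical facts. One is Dietzmann's lemma:
an element of finite order with finitely many conjugates lies in a finite
normal subgroup. The other is P.~M.~Neumann's separation lemma:
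\begin{quote}
\noindent
\textbf{\cite{PMN:finitary}, Lemma 2.3.} \;
Suppose that a group $G$ acts on a set with no finite orbits, and that $F_1$
and $F_2$ are finite subsets. Then $F_1^g\cap F_2=\emptyset$ for some
$g\in G$.
\end{quote}

\begin{theorem}
\label{thm:infinite}
Let $H$ be a subgroup of an arbitrary group $G$ such that
$\abs{H:H\cap H^g}\leq n$ for all $g\in G$, and let $0<\lambda<1$. Then some
normal subgroup $N$ of $G$ satisfies
\[
\abs{H:H\cap N}^{\lambda}\,\abs{N:H\cap N}^{1-\lambda}\leq n \, .
\]
\end{theorem}

\begin{proof}
Among the normal subgroups of $G$ which are commensurable with~$H$, choose $M$
so that $s:=\abs{H:H\cap M}$ is minimal. By Dietzmann's lemma, every
non-identity element of the finite group $HM/M$ has infinitely many conjugates
in $G/M$.

Let $L_0$ be the core of $H\cap M$ in~$M$. Among the normal subgroups of $G$
which lie in $M$ with finite index, choose $K$ so that $\abs{K:K\cap L_0}$ is
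minimal. Put $L=K\cap L_0$, which is a normal subgroup of finite index in~$K$,
and put $t=\abs{K:H\cap K}$. Every subgroup $U$ with $L\leq U<K$ has
infinitely many $G$-conjugates. For otherwise the core $K_1$ of $U$ in $G$
would have finite index in~$M$, and
$\abs{K_1:K_1\cap L_0}\leq\abs{U:L}<\abs{K:L}$.

Let $F$ be the finite set consisting of these subgroups $U$ and of the
non-identity elements of $HM/M$. Let $G_0=C_G(M/K)$, a normal subgroup of
finite index in~$G$. It has no finite orbits on the union of the $G$-conjugates
of~$F$. So for each $x\in G$, the separation lemma gives an element
$g\in xG_0$ with $F^g\cap F=\emptyset$. This has two consequences. First,
$H\cap H^g\leq M$. Second, $LL^g=K$, since otherwise $LL^g$ would belong to
$F\cap F^g$. Hence $(H\cap K)(H^g\cap K)=K$, and so
$\abs{H\cap K:H\cap H^g\cap K}=t$.

Write $\tilde H$ for the image of $H\cap M$ in the finite group $M/K$. The
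image of $H\cap H^g$ in $M/K$ lies in
$\tilde H\cap\tilde H^g=\tilde H\cap\tilde H^x$. Computing the index of
$H\cap H^g$ in $H$ along the series $K\leq M\leq G$, we obtain
\[
n\geq\abs{H:H\cap H^g}\geq s\cdot|\tilde H:\tilde H\cap\tilde H^x|\cdot t \, .
\]
The conjugates of $\tilde H$ in the finite group $(G/G_0)\ltimes(M/K)$ are
exactly the subgroups $\tilde H^x$. Apply Corollary~\ref{coroll:finite} there,
and intersect the resulting normal subgroup with $M/K$; doing so increases
neither index. This yields $N\trianglelefteq G$ with $K\leq N\leq M$, such
that $\tilde N=N/K$ satisfies
\[
|\tilde H:\tilde H\cap\tilde N|^{\lambda}\,
|\tilde N:\tilde H\cap\tilde N|^{1-\lambda}\leq\frac{n}{st} \, .
\]
The result follows, because
$\abs{H:H\cap N}=s\,|\tilde H:\tilde H\cap\tilde N|$ and
$\abs{N:H\cap N}=t\,|\tilde N:\tilde H\cap\tilde N|$.
\end{proof}

\section{Soluble groups}
\label{section:soluble}
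\noindent
We begin with the standard fact that is also used for metabelian groups in
\cite[\S6]{GHM}.

\begin{lemma}[Lemma 4.6 of~\cite{Isaacs}]
\label{lemma:cyclic}
Suppose that the finite group $G=A\langle g\rangle$ has $A$ as an abelian
normal subgroup. Then $a\mapsto[a,g]$ is a homomorphism from $A$ onto~$G'$
with kernel $C_A(g)$. In particular $\abs{G'}=|g^G|$.
\end{lemma}

\begin{lemma}
\label{lemma:step}
Let $C$ be a normal subgroup of prime index in the finite group~$G$, let
$g\in G\setminus C$, and put $H_C=\{x\in C\mid[x,g]\in C'\}$. Then $H_C$ is a
subgroup containing~$C'$, and
\[
\abs{C:H_C}=\abs{G':C'}\leq|g^G| \, .
\]
Moreover $|x^C|\leq\frac12|x^G|$ for all $x\in C\setminus H_C$.
\end{lemma}

\begin{proof}
The first part is Lemma~\ref{lemma:cyclic} for $G/C'$. If $x\in C$ commutes
with an element outside~$C$, then $xC'$ is central in $G/C'$, and $x\in H_C$.
So $C_G(x)\leq C$ for all $x\in C\setminus H_C$, which gives
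$|x^G|=\abs{G:C}|x^C|$.
\end{proof}

\begin{notn}
If $D\trianglelefteq G$ and $G/D$ is cyclic, then $\Gen(G,D)$ denotes the set
of all $x\in G$ with $G=D\langle x\rangle$. This set is a union of cosets
of~$D$, and it generates~$G$. So it lies in no proper subgroup.
\end{notn}

\noindent
Parts (\ref{enum:b}) and (\ref{enum:c}) of the next result serve only to carry
the induction. The idea of allowing two exceptional subgroups, and merging
them by passing to a third maximal subgroup, is taken from Skutin's work on
$p$-groups~\cite{Skutin}.

\begin{theorem}
\label{thm:induction}
Let $G$ be a finite soluble group, let $D\trianglelefteq G$ with $G/D$ cyclic,
and let $r\geq1$ be real. Put $\Gen=\Gen(G,D)$.
\begin{enumerate}
\item
\label{enum:a}
If $|x^G|\leq r$ for all $x\in\Gen$, then $\abs{G'}\leq T(r)$.
\item
\label{enum:b}
Let $G'\leq H\leq G$ with $\abs{G:H}\geq3$. If $|x^G|\leq r$ for all
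$x\in\Gen\setminus H$, then $\abs{G'}\leq T(r)$.
\item
\label{enum:c}
Let $H\leq G$ with $\abs{G:H}=2$. If $|x^G|\leq r$ for all
$x\in\Gen\setminus H$, and $|x^G|\leq2r$ for all $x\in\Gen$, then
$\abs{G'}\leq r\,T(r)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We use induction on~$\abs{G}$, assuming all three parts for smaller groups.
If $C$ is a normal subgroup of prime index with $D\nleq C$, then
$C/(C\cap D)\cong G/D$ and $\Gen(C,C\cap D)=\Gen\cap C$. We claim:
\begin{quote}
$(*)$ \; Let $C$ be such a subgroup, and let $g\in G\setminus C$. If
$|x^G|\leq r$ for $x=g$ and for all $x\in\Gen\cap C$, then
$\abs{G'}\leq T(r)$.
\end{quote}
Indeed, put $c=\abs{G':C'}$. By Lemma~\ref{lemma:step} we have $c\leq r$ and
$\abs{C:H_C}=c$, and $|x^C|\leq r/2$ for all $x\in(\Gen\cap C)\setminus H_C$.
If $c=1$, then part~(\ref{enum:a}) for $C$ proves the claim. If $c\geq3$, then
part~(\ref{enum:b}) for $C$ gives $\abs{G'}\leq c\,T(r/2)\leq T(r)$. If $c=2$,
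then part~(\ref{enum:c}) for $C$ gives
$\abs{G'}\leq2\cdot\frac r2\,T(r/2)=T(r)$. So $(*)$ holds.

\smallskip
\emph{Part~(\ref{enum:a}).} We may suppose that $G'\neq1$. If some normal
subgroup $C$ of prime index does not contain~$D$, then we apply $(*)$ with any
$g\in\Gen\setminus C$. So suppose that there is no such~$C$. Then $D/G'$ lies
in the Frattini subgroup of $G/G'$. Hence $G=G'\langle g\rangle$ for some~$g$,
and $\Gen=\Gen(G,G')$.

Choose a chief factor $V=G'/L$ of~$G$. It is an elementary abelian $p$-group,
of order $v$ say, and it is irreducible under~$\langle g\rangle$. By
Lemma~\ref{lemma:cyclic} for $G/L$, we have $V=[V,g]$ and $C_V(g)=1$. So
$v\geq3$, and $K:=L\langle g\rangle$ is a non-normal maximal subgroup of
index~$v$, with $K/L=C_{G/L}(gL)$. The same applies to any $x\in\Gen(K,L)$ in
place of~$g$. Such an $x$ therefore lies in $\Gen$ and has $C_G(x)\leq K$,
whence $|x^K|\leq r/v$. In particular $r\geq v$, and induction gives
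\[
\abs{K'}\leq T(r/v) \, .
\]

As $K$ is maximal and not normal, there is a conjugate $g_1$ of $g$ with
$G=\langle L,g,g_1\rangle$. Thus
\[
[L,G]/L'=[L/L',g]\,[L/L',g_1] \, .
\]
By Lemma~\ref{lemma:cyclic}, the first factor is $K'/L'$ and has order at most
$|g^K|\leq r/v$. The second factor is conjugate to the first. So
\[
\abs{[L,G]}\leq\frac rv\,T(r/v) \, .
\]

Now use bars for images in $G/[L,G]$, where $\bar L$ is central. By
Lemma~\ref{lemma:cyclic}, the map $a\mapsto[a,g]$ is surjective on
$\bar G'/\bar G''$, and hence injective. It follows that $\bar L=\bar G''$. So
commutation induces a $g$-invariant alternating bilinear map
$V\times V\to\bar L$ whose values generate~$\bar L$. Fix $1\neq w\in V$. Its
images under $\langle g\rangle$ generate~$V$, and
$[w^{g^i},u]=[w,u^{g^{-i}}]$ for all $u\in V$. So the homomorphism
$u\mapsto[w,u]$ maps $V$ onto~$\bar L$. Its kernel contains~$w$, and therefore
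$|\bar L|\leq v/p$. Altogether,
\[
\abs{G'}=v\,|\bar L|\,\abs{[L,G]}\leq r\cdot\frac vp\cdot T(r/v) \, .
\]
We have $v/p\leq T(v/2)$: this is clear for $v=3$, and follows from
Eqn.~\eqref{eqn:T} for $v\geq4$. Using Eqn.~\eqref{eqn:T} again, we conclude
that $\abs{G'}\leq r\,T(r/2)=T(r)$.

\smallskip
\emph{Parts (\ref{enum:b}) and (\ref{enum:c}).} In part~(\ref{enum:b}) we may
enlarge $H$ until its index is an odd prime or~$4$. So in both parts
$\abs{G:H}$ is a power of a prime~$p$. Let $M\geq H$ have index $p$ in~$G$. If
$G/(D\cap M)$ is cyclic, then $\Gen(G,D\cap M)\subseteq\Gen\setminus H$, and
part~(\ref{enum:a}) gives $\abs{G'}\leq T(r)$.

Otherwise $D$ lies in a unique subgroup $E$ of index~$p$, and $E\neq M$. Then
$G/(E\cap M)\cong C_p\times C_p$, and we choose a third subgroup $C$ of
index~$p$ containing $E\cap M$. We have $D\nleq C$. Since $C\cap M\leq E$ and
$\Gen\cap E=\emptyset$, we see that
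\begin{equation}
\label{eqn:merge}
|x^G|\leq r \quad\text{for all $x\in\Gen\cap C$.}
\end{equation}

For part~(\ref{enum:b}), we first note that some $y\in G$ lies outside
$E\cup C\cup H$. If $p$ is odd, this is because $C_p\times C_p$ is not a union
of three proper subgroups. If $p=2$, then $M\setminus E$ is disjoint from $E$
and~$C$; and it is not contained in~$H$, because it generates $M$ and $H<M$.
Choose $g$ whose image in $G/G'$ has the same $p$-part as the image of~$y$,
and the same $p'$-part as the image of some element of~$\Gen$. Then
$g\in\Gen\setminus(C\cup H)$, so $|g^G|\leq r$. By Eqn.~\eqref{eqn:merge} we
may apply~$(*)$.

For part~(\ref{enum:c}), choose $g\in\Gen\setminus C$ and put
$c=\abs{G':C'}$. Lemma~\ref{lemma:step} gives $c\leq2r$. By
Eqn.~\eqref{eqn:merge} and part~(\ref{enum:a}) for~$C$, we have
$\abs{C'}\leq T(r)$. So we are done unless $c>r$. In that case $H_C<C$, so the
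set $(\Gen\cap C)\setminus H_C$ is nonempty, and its elements satisfy
$|x^C|\leq r/2$. Hence $r\geq2$ and $c\geq3$. Now part~(\ref{enum:b}) for $C$
gives
\[
\abs{G'}\leq2r\,T(r/2)=2\,T(r)\leq r\,T(r) \, . \qedhere
\]
\end{proof}

\section{Insoluble groups}
\label{section:insoluble}

\begin{theorem}
\label{thm:insoluble}
Suppose that $G$ is a finite insoluble group whose largest conjugacy class has
$n$ elements. Then $\abs{G'}\leq T(n)$.
\end{theorem}

\begin{proof}
Suppose that $\abs{G'}>T(n)$, and put $k=\log n$. By
Lemma~\ref{lemma:sixteen} below we have $k\geq4$. Let $A$ be the normal
subgroup given by Theorem~\ref{thm:central} for $\lambda=(k-1)/(k+1)$. Put
$B=[A,G]$, $m=\abs{G:A}$ and $a=\log m$. Raising the inequality of that
theorem to the power $(k+1)/2$, we get
\begin{equation}
\label{eqn:key}
m^{(k-1)/2}\,\abs{B}\leq T(n) \, .
\end{equation}
The group $E=G/B$ has the central subgroup $A/B$ of index~$m$, and
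\begin{equation}
\label{eqn:Elarge}
\abs{E'}>m^{(k-1)/2} \, .
\end{equation}
In particular $m>1$.

Suppose first that $G/A$ is soluble, so that $E$ is soluble too. The size of
each class of $E$ is a proper divisor of~$m$. Hence
Theorem~\ref{thm:soluble} gives $\abs{E'}\leq T(m/2)=m^{(a-1)/2}$. Comparison
with Eqn.~\eqref{eqn:Elarge} shows that $m>n$, and then Eqn.~\eqref{eqn:key}
shows that $\abs{B}<n$. Now $B$ is insoluble and therefore non-abelian, so
every coset of $B$ in $G$ contains an element $y$ which does not
centralize~$B$. For such an element,
\[
n\geq|y^G|=\abs{G:C_G(y)B}\,\abs{B:C_B(y)}\geq2\,|(yB)^E| \, .
\]
A second application of Theorem~\ref{thm:soluble} gives
$\abs{G'}=\abs{B}\abs{E'}\leq n\,T(n/2)=T(n)$, a contradiction.

So $G/A$ is insoluble. By Burnside's $p^aq^b$ theorem, $m$ has at least three
prime divisors. Write $m=\prod_{p\mid m}p^{e_p}$, and put
$c=\sum_{p\mid m}(e_p-1)\log p$. Then
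\[
a\geq c+\log30>c+\tfrac{14}3 \, .
\]
On the other hand, Eqn.~\eqref{eqn:key} gives
\[
a\leq\frac{k(k+1)}{k-1}=k+2+\frac2{k-1}\leq k+\tfrac83 \, .
\]
Hence $k-3>c-1$. Next we use the identity $e(e+1)=2e+e(e-1)$ and the
inequality $e_p\leq c+1$. Together with Eqn.~\eqref{eqn:Elarge} and
Lemma~\ref{lemma:Schur} below, they show that
\[
a(k-1)<2\log\abs{E'}\leq\sum_{p\mid m}e_p(e_p+1)\log p\leq2a+c(c+1) \, .
\]
As $a>c+4$ and $k-3\geq\max(1,c-1)$, it follows that
\[
(c+4)\max(1,c-1)<c(c+1) \, .
\]
For $0\leq c\leq2$ this says that $c^2>4$, and for $c\geq2$ it says that
$2c<4$. Both are absurd.
\end{proof}

\begin{lemma}
\label{lemma:sixteen}
Every finite insoluble group has a conjugacy class with at least $16$
elements.
\end{lemma}

\begin{proof}
Otherwise some non-abelian simple group $S$ has all its classes of size at
most~$15$. Apply Theorem~\ref{thm:central} to $S$ with $\lambda=\frac12$.
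Whether $A=1$ or $A=S$, the conclusion is that $\abs{S}\leq225$. It is
classical that $S$ is then $A_5$ or $\mathrm{PSL}_2(7)$. But these groups have
classes of size $20$ and $56$, respectively.
\end{proof}

\begin{lemma}
\label{lemma:Schur}
Suppose that the finite group $E$ has a central subgroup $Z$ of index
$\prod_pp^{e_p}$. Then $\abs{E'}\leq\prod_pp^{e_p(e_p+1)/2}$.
\end{lemma}

\begin{proof}
This is well known. The group $E'\cap Z$ is a homomorphic image of the Schur
multiplier of $E/Z$. The $p$-part of this multiplier embeds in the multiplier
of a Sylow $p$-subgroup of $E/Z$ (see \cite[V, \S\S23--25]{Huppert}), and the
latter has order at most $p^{e_p(e_p-1)/2}$ by a theorem of
J.~A.~Green~\cite{Green}. Finally, $\abs{E':E'\cap Z}\leq\abs{E:Z}$.
\end{proof}

\section{Commuting probability}
\label{section:commuting}
\noindent
Let $\varepsilon$ be the probability that two independent uniform elements of
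a finite group $G$ commute. P.~M.~Neumann~\cite{PMN:two} showed that $G$ has a
subgroup $A$ for which $\abs{G:A}$ and $\abs{A'}$ are bounded in terms
of~$\varepsilon$; see also Eberhard~\cite{Eberhard}. Conversely, every
subgroup $A$ satisfies $\varepsilon\geq\abs{G:A}^{-2}\abs{A'}^{-1}$. So the
following bound is best possible up to the value of the exponent. Its first
step is modelled on an argument of Lampert~\cite{Lampert} for trilinear forms.

\begin{corollary}
\label{coroll:commuting}
Suppose that the finite group $G$ has commuting probability~$\varepsilon$.
Then $\abs{G:A}\abs{A'}\leq\varepsilon^{-3}$ for some subgroup $A$ of~$G$.
\end{corollary}

\begin{proof}
Choose $(x,y)$ uniformly from the $\varepsilon\abs{G}^2$ commuting pairs. Both
$|x^G|$ and $|y^G|$ have expectation $1/\varepsilon$. By concavity, the
expectation of $\log|y^G|+2\log|x^G|$ is at most $3\log(1/\varepsilon)$.
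Given~$y$, the element $x$ is uniform on $K=C_G(y)$. So for some $y$ we have
$\abs{G:K}\,n^2\leq\varepsilon^{-3}$, where $n$ is the geometric mean of the
numbers $|x^K|$ for $x\in K$. Theorem~\ref{thm:central}, applied to $K$ with
$\lambda=\frac12$, provides $A\leq K$ with $\abs{K:A}\abs{[A,K]}\leq n^2$.
\end{proof}

\begin{rk}
In Neumann's theorem $A$ can be taken to be normal in~$G$. We do not claim
this in Corollary~\ref{coroll:commuting}.
\end{rk}

\end{document}
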